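\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title{\textbf{\textsc{Finite generation of homology for the Torelli groups of finite covers}}}
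\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The mapping classes of a surface that lift to a given finite regular cover act on the first homology of the cover. The kernel of this action is the Torelli group of the cover. For every finite deck group $G$ and every $k$, we prove that the $k$-th integral homology group of this kernel is finitely generated once the genus of the base is at least $2(k+1)((k+1)(k+2)+|G|)$. The same follows for the centraliser of $G$ in the Torelli group of a closed surface with a $G$-action. For trivial $G$, finite generation is a recent theorem of Gaifullin. Our proof uses a vanishing result for the twisted homology of configuration spaces, and a finiteness criterion for modules over arithmetic groups that does not need bounded generation.
\end{abstract}

\section*{Introduction}

Many natural representations of mapping class groups are built from the first homology of a surface or of one of its finite covers. The stable homology is known for tensor powers of the homology of the surface itself (see \cite{Kaw,Sou}). Souli\'e \cite{Sou} also treats coefficients that factor through symmetric groups, and Putman \cite{PutL} treats level structures and abelian covers. These computations take one family of coefficients at a time. All the coefficients attached to a given cover are governed by a single group, which is the subject of this paper.

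Let $G$ be a finite group, $S$ a compact oriented surface with non-empty boundary, and $\widetilde S\to S$ a connected regular cover with deck group $G$. Let $\Sigma$ be the closed surface obtained by capping the boundary of $\widetilde S$. The mapping classes of $S$ that lift to $\widetilde S$, fixing its boundary pointwise, form a subgroup $\M(S)$ of finite index. It acts on $H_1(\Sigma;\Z)$ by the \emph{Prym representation} \cite{Loo97,PW,GLLM}. Writing $\Gamma(S)$ for the image, we have an exact sequence
\[
1\longrightarrow \I(S)\longrightarrow \M(S)\longrightarrow \Gamma(S)\longrightarrow 1,
\]
and we call $\I(S)$ the \emph{Torelli group of the cover}. Its homology is the twisted homology of $\M(S)$ with the universal coefficients $\Z[\Gamma(S)]$. For any $\Gamma(S)$-module $V$, the Lyndon--Hochschild--Serre spectral sequence expresses $H_*(\M(S);V)$ through the homology of $\Gamma(S)$ with coefficients in $H_*(\I(S);V)$. In large genus $\Gamma(S)$ is arithmetic (see \cite{Loo}), so the unknown ingredient is the homology of $\I(S)$. The first question is whether it is finitely generated.

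For trivial $G$ this was a long-standing problem about the usual Torelli group. Johnson \cite{Joh} settled degree $1$, and Minahan and Putman \cite{MP} settled degree $2$ rationally. Gaifullin \cite{Gai} recently proved finite generation in all degrees $k\le g-2$, where $g$ is the genus. This was the hypothesis under which Kupers and Randal-Williams \cite{KRW} had computed the stable rational cohomology. For non-trivial $G$ and a base of large genus we know of no earlier result, even in degree $1$ for double covers. We treat all finite groups and all degrees. Put
\[
g_k=2(k+1)\bigl((k+1)(k+2)+|G|\bigr).
\]

\begin{thmA}[Theorem \ref{thm:main}]
If $S$ has genus at least $g_k$, then $H_k(\I(S);\Z)$ is a finitely generated abelian group. Moreover, a finite index subgroup of the arithmetic group $\Gamma(S)$ acts on $H_k(\I(S);\Q)$ through an algebraic representation.
\end{thmA}

There is no condition on the number of boundary components or on the monodromy around them, so branched covers are included. We deduce the following.

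\begin{thmB}[Corollaries \ref{cor:partial} and \ref{cor:closed}]
The $k$-th integral homology group of each of the following groups is finitely generated.
\begin{enumerate}
\item The kernel of the action of $\M(S)$ on $eH_1(\Sigma;\Q)$, where $e$ is a central idempotent of $\Q[G]$ and $S$ has genus at least $g_k$.
\item The centraliser of $G$ in the Torelli group of a closed surface $\Sigma$, where $G$ acts on $\Sigma$ faithfully and preserving the orientation, and $\Sigma/G$ has genus at least $g_k$.
\end{enumerate}
\end{thmB}

For $G=\Z/2$, the first item covers the kernel of the classical Prym representation. The second item describes the homology of the moduli space of curves with a $G$-action of given topological type and a marking of their first homology.

Theorem A is deduced from a statement about single elements of $\Gamma(S)$. Let $\omega$ be the intersection form of $\Sigma$. Call $x\in H_1(\Sigma;\Z)$ \emph{isotropic} if $\omega(x,\gamma x)=0$ for all $\gamma\in G$, and in that case put $t_x(z)=z+\sum_{\gamma\in G}\omega(\gamma x,z)\gamma x$.

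\begin{thmC}[Theorem \ref{thm:unip}]
If $S$ has genus at least $g_k$ and $x$ is isotropic, then $t_x^4$ lies in $\Gamma(S)$, and every element of $H_k(\I(S);\Z)$ is killed by a power of $t_x^4-1$.
\end{thmC}

The plan of proving that transvections are unipotent and then deducing finiteness is due to Gaifullin, but neither step of his proof is available for covers. His first step uses Minahan's theorem that the complex of homologous curves is highly acyclic, and we know no analogue for covers. We use instead a complex of subsurfaces over which the cover is trivial, of the kind introduced by Putman \cite{Put}. On such a complex $t_x$ does not centralise the stabilisers. We control it by writing it in terms of maps that push handles around the surface. Pushing maps and Birman exact sequences are familiar tools in this subject (see \cite{Sou,MP}). The new ingredient is a vanishing result for the resulting configuration spaces, Proposition \ref{prop:kill}. Gaifullin's second step uses bounded generation of $\Sp_{2g}(\Z)$. Here $\Gamma(S)$ involves unitary groups over division algebras, and we use a Lie algebra argument instead.

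The bound $g_k$ is not meant to be optimal, and for trivial $G$ it is worse than Gaifullin's. We do not prove that the group $\I(S)$ itself is finitely generated. We also do not treat bases of small genus, such as the branched covers of the disc discussed in \cite{MW}.

Section \ref{sec:frame} sets up covers, transvections and the complex of blocks. Section \ref{sec:unip} proves the vanishing result and Theorem C. Section \ref{sec:fin} proves the finiteness criterion and Theorems A and B.

\paragraph{General notations.}
The finite group $G$ is fixed throughout, and $\gamma,\delta$ denote its elements. Homology has integer coefficients unless others are shown. For an abelian group $M$ we write $M_\Q=M\otimes\Q$. An automorphism $f$ is \emph{unipotent on} an element $u$ if $(f-1)^\nu u=0$ for some $\nu$. It is \emph{locally unipotent} if it is unipotent on every element. Boundary connected sum is written $\natural$.

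\tableofcontents

\section{Topological framework}\label{sec:frame}

\paragraph{Prym representations.}
A \emph{$G$-surface} is a compact connected oriented surface $S$ with non-empty boundary, together with a connected regular cover $\widetilde S\to S$ with deck group $G$. Its genus is the genus of $S$. We let $H(S)$ be the first homology of the closed surface obtained by capping $\widetilde S$, with its intersection form $\omega$.

Let $\M(S)$ be the group of isotopy classes of $G$-equivariant diffeomorphisms of $\widetilde S$ that are the identity near the boundary. It has finite index in the mapping class group $\Mod(S)$, so it is of type $FP_\infty$ \cite{Har}. We write $\rho$ for its action on $H(S)$, $\Gamma(S)$ for the image of $\rho$, and $\I(S)$ for the kernel.

\paragraph{Transvections.}
For $v,w\in H(S)_\Q$, write $v\perp w$ if $\omega(v,\gamma w)=0$ for all $\gamma$. Thus $v$ is isotropic if $v\perp v$. Define an equivariant endomorphism by
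\[
D(v,w)(z)=\sum_{\gamma}\bigl(\omega(\gamma v,z)\,\gamma w+\omega(\gamma w,z)\,\gamma v\bigr).
\]
It is symmetric and bilinear in $(v,w)$, and $D(\gamma v,\gamma w)=D(v,w)$. If $v$ and $w$ are isotropic and orthogonal, we put
\[
t_v=1+\tfrac12D(v,v),\qquad E(v,w)=1+D(v,w).
\]
These are equivariant symplectic automorphisms. When $v$ and $w$ range over a submodule on which $\omega$ vanishes, all products of the $D(v,w)$ are zero. Hence these automorphisms commute, $E$ is biadditive, and
\begin{equation}\label{eq:polar}
t_{v+w}=t_v\,t_w\,E(v,w),\qquad t_{\gamma v}=t_v,\qquad t_{2v}=t_v^4 .
\end{equation}
An equivariant symplectic automorphism $f$ conjugates $t_v$ to $t_{fv}$ and $E(v,w)$ to $E(fv,fw)$.

A \emph{hyperbolic pair} is a pair $(a,b)$ of isotropic elements of $H(S)$ such that $\omega(a,b)=1$ and $\omega(a,\gamma b)=0$ for $\gamma\ne1$.

\begin{lem}\label{lem:formulas}
Let $(a,b)$ be a hyperbolic pair, and let $Z_a$ be the group generated by the $E(a,\gamma a)$. All the other vectors below are assumed orthogonal to $a$ and $b$.
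\begin{enumerate}
\item If $v\perp w$, then $[D(v,a),D(w,b)]=D(v,w)$.
\item If $v$ is isotropic, then $E(v,a)E(v,b)=E(v,a+b)\,t_v$ and $E(v,b)E(v,a)=E(v,a+b)\,t_v^{-1}$.
\item Let $y_1,\dots,y_s\in H(S)$ be isotropic. Then the $E(y_j,a)$ commute modulo $Z_a$. If $x=\sum y_j$ is isotropic, then $\bigl(\prod_jE(y_j,a)\bigr)^2\in E(2x,a)Z_a$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a',b'\in\{a,b\}$, direct expansion gives
\[
D(v,a')D(w,b')(z)=\sum_{\gamma,\delta}\bigl(\omega(\gamma a',\delta b')\,\omega(\delta w,z)\,\gamma v+\omega(\gamma v,\delta w)\,\omega(\delta b',z)\,\gamma a'\bigr).
\]
The first two statements follow. For a function $c\colon G\to\Z$, put $\bar c(\gamma)=c(\gamma^{-1})$ and
\[
Q_c(z)=\sum_{\gamma,\delta}c(\gamma^{-1}\delta)\,\omega(\delta a,z)\,\gamma a .
\]
Then $Q_c$ has zero product on both sides with every $D(v,a)$ and every $Q_{c'}$. Also $Q_{c+\bar c}=\sum_\gamma c(\gamma)D(a,\gamma a)$, so $1+Q_{c+\bar c}\in Z_a$.

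The expansion gives $D(y_i,a)D(y_j,a)=Q_{c_{ij}}$, where $c_{ij}(\gamma)=\omega(y_i,\gamma y_j)$. Since $c_{ji}=-\bar c_{ij}$, the commutator of $E(y_i,a)$ and $E(y_j,a)$ is $1+Q_{c_{ij}+\bar c_{ij}}\in Z_a$. Finally $\prod_jE(y_j,a)=E(x,a)(1+Q_c)$ with $c=\sum_{i<j}c_{ij}$. Isotropy of $x$ says that $c=\bar c$, so $(1+Q_c)^2\in Z_a$.
\end{proof}

\paragraph{Blocks.}
A simple closed curve $d\subset S$ is \emph{split} if it lifts to closed curves in $\widetilde S$. The class $y\in H(S)$ of an oriented lift is called a \emph{simple class}. It is isotropic, the Dehn twist $T_d$ lies in $\M(S)$, and with the appropriate convention $\rho(T_d)=t_y$.

\begin{defn}
A \emph{block} is a subsurface $\Delta\subset S$ with one boundary component over which the cover is trivial. A \emph{handle} is a block of genus one.
\end{defn}

We always choose a lift of a block $\Delta$, and so regard $H_1(\Delta)$ as a subgroup of $H(S)$. Joining $\Delta$ to $\partial S$ by an arc, we write $S=S_0\natural\Delta$. Then $S_0$ is a $G$-surface, and there is an orthogonal decomposition
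\[
H(S)=H(S_0)\oplus\bigl(\Z[G]\otimes H_1(\Delta)\bigr).
\]
The subgroups $\M(S_0)$ and $\Mod(\Delta)$ of $\M(S)$ commute, and each acts only on its own summand. In particular $\I(S)\cap\M(S_0)=\I(S_0)$, and $\Sp(H_1(\Delta))\subset\Gamma(S)$. We say that $\Delta$ is \emph{orthogonal to $x$} if $x\in H(S_0)$.

The pigeonhole argument in the next lemma goes back to Dunfield and Thurston \cite{DT}.

\begin{lem}\label{lem:blocks}
Let $S$ be a $G$-surface, and let $F\subset S$ be a subsurface with one boundary component.
\begin{enumerate}
\item If $F$ has genus at least $h+|G|-1$, then it contains a block of genus $h$.
\item If $F$ has genus at least $h+2|G|-1$ and $x\in H(S)$, then $F$ contains a block of genus $h$ orthogonal to $x$.
\item If $S$ contains a handle, then every element of $H(S)$ is a sum of simple classes.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $G_F\subset G$ be the monodromy group of $F$. We show by induction on $|G_F|$ that $F$ contains a handle if its genus $n$ is at least $|G_F|$. The statement then follows by repeating this in the complement of the handle, and joining the handles by bands.

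Take based loops $\alpha_1,\dots,\alpha_n$ such that each product $\alpha_{i+1}\cdots\alpha_j$ is represented by a non-separating simple closed curve. Two of the $n+1$ products $\alpha_1\cdots\alpha_i$, $0\le i\le n$, have the same monodromy. Hence there is a non-separating split curve $a$. Write $F=T\natural F'$, where $T$ is a one-holed torus containing $a$ and a curve $b$ that meets $a$ once. If $G_{F'}\neq G_F$, the induction hypothesis applies to $F'$. Otherwise, cut along $a$ and push one of the two new boundary circles along a loop in $F'$ whose monodromy cancels that of $b$. This turns $b$ into a split curve meeting $a$ once, and a neighbourhood of the two curves is a handle.

(2) By (1), $F$ contains a block of genus $h+|G|$. A linear form on the homology of a block is a multiple of the intersection number with a non-separating simple closed curve. It therefore vanishes on a sub-block whose genus is smaller by one. Apply this in turn to the $|G|$ forms $\omega(\gamma x,-)$.

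(3) Write $S=S_0\natural T$, where $T$ is a handle with curves $a,b$. Any $y\in H(S_0)$ is represented by a loop in $\widetilde S_0$. Pushing one side of $a$ along this loop carries $b$ to a simple class in $b\pm y+\Z[G]a$. Translates and negatives of simple classes are simple, so the statement follows.
\end{proof}

\paragraph{The complex of blocks.}
Let $I$ be a non-empty finite union of disjoint open intervals in $\partial S$. A \emph{tethered subsurface} of genus $m$ is an isotopy class of oriented embeddings into $S$ of a model surface of genus $m$ with one boundary component, together with an arc joining its boundary to $I$. Let $Y_m(S,I)$ be the simplicial complex whose simplices are collections of tethered subsurfaces of genus $m$ that can be realised disjointly. We use the following theorem, whose case $m=1$ is due to Hatcher and Vogtmann \cite{HV}.

\begin{thm}[{Putman \cite[Theorem D]{Put}}]\label{thm:putman}
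If $S$ has genus $g$, then $Y_m(S,I)$ is $\frac{g-2m-1}{m+1}$-connected.
\end{thm}

For $x\in H(S)$, let $X_r(S,x)\subset Y_r(S,I)$ be the full subcomplex spanned by the tethered blocks orthogonal to $x$. For a $p$-simplex $\sigma$, let $S_\sigma$ be the complement of a neighbourhood of its blocks and tethers. This is a $G$-surface of genus $g-(p+1)r$, and $x\in H(S_\sigma)$. The order of the tethers along $I$ is preserved by $\M(S)$. Hence the stabiliser of $\sigma$ in $\M(S)$ fixes each vertex and equals $\M(S_\sigma)$.

The proof of the next result follows Putman's treatment of vanishing subsurfaces in \cite{Put}.

\begin{prop}\label{prop:acyclic}
If $S$ has genus $g\ge(k+1)(r+2|G|)$, then $X_r(S,x)$ is $(k-1)$-acyclic.
\end{prop}

\begin{proof}
Put $m=r+2|G|-1$, $X=X_r(S,x)$ and $Y=Y_m(S,I)$. By Theorem \ref{thm:putman}, $Y$ is $(k-1)$-connected. Let $X'$ be the complex whose simplices are disjoint collections of vertices of $X$ and of $Y$. By Lemma \ref{lem:blocks}(2), we can choose a vertex of $X$ inside each vertex of $Y$. This defines a simplicial retraction $X'\to X$, so it suffices to treat $X'$.

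Filter $X'$ by the number of vertices of a simplex that lie in $X$. The first stage is $Y$. The successive quotients are wedges, over the $p$-simplices $\sigma$ of $X$, of the $(p+1)$-fold suspensions of $Y_m(S_\sigma,I\cap S_\sigma)$. Since $r\le m+1$, the last complex is $(k-p-2)$-connected. All the quotients are therefore $(k-1)$-acyclic, and so is $X'$.
\end{proof}

\section{Unipotence of transvections}\label{sec:unip}

We first study the homology classes of $\I(S)$ that come from the complement of a large block. We then pass to all classes by means of Proposition \ref{prop:acyclic}.

\textbf{In Sections \ref{ss:conf} and \ref{ss:classes} we fix $k\ge0$, put $r=(k+1)(k+2)$, and fix a $G$-surface $S=S_0\natural\Delta$, where $\Delta$ is a block of genus $r$. We also fix a class $u$ in the image of $H_k(\I(S_0))\to H_k(\I(S))$.}

Let $a_1,b_1,\dots,a_r,b_r$ be standard curves in $\Delta$. We use the same letters for their classes in $H(S)$. Put $L=\bigoplus_i\Z[G]a_i$, and let $Z$ be the abelian group generated by the $t_l$ with $l\in L$. By \eqref{eq:polar}, $Z$ is generated by the $t_{a_i}$ and the $E(a_i,\gamma a_j)$.

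\subsection{A vanishing result for configuration spaces}\label{ss:conf}

Let $S'$ be the $G$-surface obtained by cutting $S$ along $a_1,\dots,a_r$. Then $H(S')=L^\perp/L\cong H(S_0)$. Regluing gives a homomorphism $\M(S')\to\M(S)$, and in this subsection $\rho$ denotes its composite with the action on $H(S)$. Put
\[
\Lambda=\rho(\I(S'))\subset\Gamma(S).
\]
The elements of $\Lambda$ act trivially on $L$ and on $L^\perp/L$. In particular they commute with $Z$.

Each $a_i$ gives two boundary circles of $S'$. The \emph{$i$-th foot} is the one whose chosen lift, oriented as a boundary, has class $a_i$. For $J\subset\{1,\dots,r\}$, let $S^J$ be the $G$-surface obtained from $S'$ by capping the feet indexed by $J$ with discs. Then $H(S^J)=H(S')$.

Let $C_J$ be the space of $J$-tuples of tangent rays to the interior of $\widetilde S^J$ whose base points have distinct images in $S^J$. The chosen lifts of the capping discs give a base configuration $c_0$. The space $C_J$ is an iterated bundle whose fibres are unit tangent bundles of connected open surfaces, so it is connected and aspherical. The components of the diffeomorphism group of $S^J$ relative to its boundary are contractible \cite{ES}. We thus have a Birman exact sequence
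\[
1\longrightarrow P_J\longrightarrow\M(S')\longrightarrow\M(S^J)\longrightarrow1,\qquad P_J=\pi_1(C_J,c_0).
\]
Note that $P_J$ is a normal subgroup of $\I(S')$, and that $P_J\subset P_{J'}$ if $J\subset J'$.

We treat two cases in parallel. In each we define, for $1\le i\le r/2$, a set of feet $J_i$ and a subset $\cS_i\subset\Lambda$.
\begin{itemize}
\item[(a)] Fix $\gamma\in G$. Put $J_i=\{2i-1,2i\}$ and $\cS_i=\Lambda\cap\{t_{a_{2i-1}+\gamma a_{2i}}\}$.
\item[(b)] Fix a simple class $y$ of $S_0$. Put $J_i=\{i\}$ and $\cS_i=\Lambda\cap E(y,a_i)^{\pm1}Z$.
\end{itemize}
In either case the elements of $\bigcup_i\cS_i$ commute with each other. Each $\cS_i$ is invariant under conjugation by $\Lambda$. In case (b) this holds because $\lambda y\in y+L$ for $\lambda\in\Lambda$.

\begin{lem}\label{lem:pants}
In either case there are pairwise disjoint arcs $K_i\subset S'$, with ends on the feet in $J_i$, and elements $f_i\in P_{J_i}$ with the following properties.
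\begin{enumerate}
\item The class $f_i$ has a representative supported over an arbitrarily thin regular neighbourhood $A_i$ of the union of $K_i$ and the feet in $J_i$.
\item Let $J$ be disjoint from $J_i$. Let $h$ be an equivariant diffeomorphism of $\widetilde S^J$ that is the identity near the boundary and acts trivially on $H(S^J)$. If the configuration $h(c_0)$ avoids the preimage of $A_i$, then $h^{-1}f_ih$ fixes $c_0$ and $\rho(h^{-1}f_ih)\in\cS_i$.
\end{enumerate}
In particular $\rho(f_i)\in\cS_i$.
\end{lem}

\begin{proof}
Cap all the feet, and choose a configuration of $r$ points in the cover as follows. In case (a), take $r/2$ disjoint short arcs in the base and lift them. Put the point $2i-1$ at one end of the $i$-th lift, and the point $2i$ at the $\gamma^{-1}$-translate of the other end. In case (b), take $r/2$ disjoint parallel split curves of $S_0$ with lifts of class $y$. Put the point $i$ on the $i$-th lift, and the remaining points away from these curves and their translates.

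Since the configuration space is connected, an equivariant isotopy moves this configuration to the base configuration. It turns the arcs or curves into disjoint arcs $K_i\subset S'$. Each $A_i$ is a pair of pants over which the cover is trivial. In case (a), let $d$ be its third boundary circle and put $f_i=T_d$. In case (b), let $d,d'$ be its two boundary circles other than the foot, and put $f_i=T_dT_{d'}^{-1}$. These classes become trivial when the feet in $J_i$ are capped, so they lie in $P_{J_i}$.

The class $h^{-1}f_ih$ lies in $\I(S')$, and is given by the same formula for the pair of pants $h^{-1}(A_i)$. The map $h$ fixes the lifts of the feet in $J_i$. So in case (a), a lift of $h^{-1}(d)$ has class $\pm(a_{2i-1}+\gamma a_{2i})$. In case (b), suitable lifts of $h^{-1}(d')$ and $h^{-1}(d)$ have classes $y'$ and $y'\pm a_i$. Here $y'\in y+L$, because $h$ acts trivially on $H(S^J)=L^\perp/L$. By \eqref{eq:polar},
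\[
t_{y'\pm a_i}\,t_{y'}^{-1}=E(y',a_i)^{\pm1}\,t_{a_i}\in E(y,a_i)^{\pm1}Z.\qedhere
\]
\end{proof}

The next proposition rests on a simple observation: a $j$-dimensional cycle of configurations can be moved so that none of its configurations meets all of $j+1$ given disjoint arcs.

\begin{prop}\label{prop:kill}
In either case, $u$ is killed by a finite product of elements $s-1$ with $s\in\bigcup_i\cS_i$.
\end{prop}

\begin{proof}
Let $\I'$ be the kernel of $\I(S')\to\Lambda$. The map $\I(S_0)\to\I(S)$ factors through $\I'$, and $H_k(\I')\to H_k(\I(S))$ is $\Lambda$-equivariant. Let $A$ be the abelian normal subgroup of $\Lambda$ generated by the $\cS_i$. Let $R$ be the localisation of $\Z[A]$ at all the $s-1$ with $s\in\bigcup_i\cS_i$, and put
\[
W=\Z[\Lambda]\otimes_{\Z[A]}R=\bigoplus_{\lambda\in\Lambda/A}\lambda\otimes R .
\]
An element $s\in\cS_i$ acts on the summand $\lambda\otimes R$ as the scalar $\lambda^{-1}s\lambda\in\cS_i$. By Shapiro's lemma and flatness,
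\[
H_k(\I(S');W)\cong H_k(\I')\otimes_{\Z[A]}R,
\]
so it is enough to show that this group vanishes. As $P_J$ is normal in $\I(S')$, it is enough to find $J$ with $H_q(P_J;W)=0$ for all $q\le k$.

Since $r/2=1+2+\dots+(k+1)$, we can partition $\{1,\dots,r/2\}$ into sets $B_0,\dots,B_k$ with $|B_j|=j+1$. Let $J(j)$ be the union of the $J_i$ with $i\in B_0\cup\dots\cup B_{j-1}$. We prove by induction on $j\le k+1$ that
\[
H_q(P_{J(j)};W)=0\quad\text{for }q<j .
\]
For $j=0$ there is nothing to prove. Assume the statement for some $j\le k$, and write $J=J(j)$. By the Lyndon--Hochschild--Serre spectral sequence, $H_q(P_{J(j+1)};W)$ vanishes for $q<j$, and for $q=j$ it is the module of coinvariants of $H_j(P_J;W)$. The commuting elements $f_i$, $i\in B_j$, lie in $P_{J(j+1)}$. So it suffices to prove the following.
\begin{quote}
$(*)$ Each class in $H_j(P_J;W)$ is killed by a polynomial in the $f_i$, $i\in B_j$, with coefficients in $R$, that takes the value $1$ when all the $f_i$ are set to $1$.
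\end{quote}

Let $\D$ be the group of equivariant diffeomorphisms of $\widetilde S^J$ that are the identity near the boundary and act trivially on $H(S^J)$. It acts transitively on $C_J$, and the stabiliser $\D_0$ of $c_0$ has group of components $\I(S')$. Hence $\mathcal W=\D\times_{\D_0}W$ is a $\D$-equivariant local system of $R$-modules on $C_J$. We have $H_*(P_J;W)=H_*(C_J;\mathcal W)$, compatibly with the action of $\I(S')$.

Consider the configurations whose image in $S^J$ meets every arc $K_i$ with $i\in B_j$. The $j+1$ arcs are disjoint, so these configurations form a closed set that is a finite union of submanifolds of codimension $j+1$. By general position, any class in $H_j(C_J;\mathcal W)$ is represented by a singular cycle that avoids this set. After subdivision, the cycle is a sum $\sum_{i\in B_j}z_i$, where the chain $z_i$ consists of configurations avoiding $K_i$. Choose the $A_i$ disjoint, and so thin that the configurations in $z_i$ avoid $A_i$.

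The diffeomorphism $f_i$ then fixes each simplex of $z_i$ pointwise. On the fibre of $\mathcal W$ over a point $h(c_0)$ of such a simplex, it acts as $\rho(h^{-1}f_ih)$. This element lies in $\cS_i$ by Lemma \ref{lem:pants}. The decomposition of $W$ now shows that $z_i$ is killed by a finite product $\theta_i$ of operators
\[
(1-s)^{-1}(f_i-s),\qquad s\in\cS_i .
\]
The $\theta_i$ commute, so $\prod_i\theta_i$ kills the cycle. This proves $(*)$.
\end{proof}

\subsection{Properties of the classes carried by the complement of a block}\label{ss:classes}

Since $\Mod(\Delta)$ commutes with $\I(S_0)$, the group $\Sp(H_1(\Delta))\subset\Gamma(S)$ fixes $u$. This group also fixes $H(S_0)$ pointwise, and it carries $(a_1,\dots,a_r)$ to any other basis of $L_0=\bigoplus_i\Z a_i$. Hence Lemma \ref{lem:pants} and Proposition \ref{prop:kill} give information for every basis of $L_0$.

\begin{lem}\label{lem:abelian}
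Let $y$ be a simple class of $S_0$. The abelian group $A_y$ generated by $Z$ and the $E(y,a_i)$ lies in $\Gamma(S)$, and $u$ is killed by a power of its augmentation ideal.
\end{lem}

\begin{proof}
By case (a) of Lemma \ref{lem:pants} and \eqref{eq:polar}, $E(a,\gamma a')\in\Gamma(S)$ whenever $(a,a')$ is part of a basis of $L_0$. Since
\[
E(a_1,\gamma a_1)=E(a_1,\gamma(a_1+a_2))\,E(a_1,\gamma a_2)^{-1},
\]
we get $Z\subset\Gamma(S)$. Case (b) then gives $A_y\subset\Gamma(S)$.

Let $\mathfrak p$ be a prime ideal of the noetherian ring $\Z[A_y]$ that contains the annihilator of $u$. Let $\chi$ be the resulting character of $A_y$, with values in the field of fractions of $\Z[A_y]/\mathfrak p$. We have to show that $\chi$ is trivial. For $a\in L_0$, the element $t_a$ fixes $u$, so $\chi(t_a)=1$.

Fix $\gamma$, and consider the bimultiplicative form $\beta(a,a')=\chi(E(a,\gamma a'))$ on $L_0$. By case (a) of Proposition \ref{prop:kill}, every basis of $L_0$ has an index $i$ with $\beta(a_{2i-1},a_{2i})=1$. Suppose that $\beta$ is non-trivial. After reordering the basis, and replacing $a_2$ by $a_1+a_2$ if necessary, we have $\beta(a_1,a_2)\ne1$. For $i\ge2$, consider the four values
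\[
\beta(a_{2i-1}+\epsilon a_1,\;a_{2i}+\epsilon'a_2),\qquad\epsilon,\epsilon'\in\{0,1\}.
\]
Their alternating product is $\beta(a_1,a_2)$, so one of them is not $1$. Making these replacements gives a basis with no index $i$ as above, a contradiction. Hence $\chi$ is trivial on $Z$.

By case (b) of Proposition \ref{prop:kill}, the character $\psi(a)=\chi(E(y,a))$ of $L_0$ now takes the value $1$ on some member of every basis. If $\psi(a_1)\neq1$, then replacing $a_i$ by $a_i+a_1$ whenever $\psi(a_i)=1$ contradicts this. The same applies to each $a_j$, so $\psi$ is trivial.
\end{proof}

\begin{lem}\label{lem:heis}
Let $X_1,X_2,X_3,t$ be automorphisms of an abelian group such that $t$ commutes with the $X_i$, and
\[
X_1X_2=X_3t,\qquad X_2X_1=X_3t^{-1}.
\]
If the $X_i$ are unipotent on an element $v$, then so is $t$.
\end{lem}

\begin{proof}
Suppose not. Invert $t-1$ on the module generated by $v$ under these automorphisms. The result is a non-zero cyclic module over the localised group ring, so it has a simple quotient $V$. The image of $v$ in $V$, still written $v$, is non-zero. By Schur's lemma, $t$ generates a subfield $K$ of the endomorphism ring of $V$, and $t\ne1$ in $K$.

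We have $X_1X_2=t^2X_2X_1$, so $X_2^jv$ is a generalised eigenvector of $X_1$ with eigenvalue $t^{2j}$. These vectors are linearly dependent, since $X_2$ is unipotent on $v$. Hence $t^2$ has finite order $n$, and $n$ is invertible in $K$. Each $X_i^n$ is then central. A power of $X_i^n-1$ kills $v$, so $X_i^n=1$ by Schur's lemma. The greatest common divisor of $X^n-1$ and $(X-1)^\nu$ in $K[X]$ is $X-1$, so $X_iv=v$. Therefore $tv=X_3^{-1}X_1X_2v=v$, which contradicts $t\neq1$.
\end{proof}

\begin{prop}\label{prop:local}
Assume that $S_0$ contains a handle, and let $x\in H(S_0)$ be isotropic. Then $t_x^4$ lies in $\Gamma(S)$ and is unipotent on $u$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:blocks}(3), $x=y_1+\dots+y_s$ for some simple classes $y_j$ of $S_0$. Let $U\subset\Gamma(S)$ be the group generated by $Z$ and the $E(y_j,a_1)$. The subgroup $Z$ is central in $U$. By Lemma \ref{lem:formulas}(3), $U/Z$ is abelian and $E(2x,a_1)\in U$.

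Let $M=\Z[U]u$, and let $\mathfrak a$ be the augmentation ideal of $Z$. By Lemma \ref{lem:abelian}, a power of $\mathfrak a$ kills $M$. The quotient $M/\mathfrak aM$ is a cyclic module over the commutative ring $\Z[U/Z]$, and by the same lemma each $E(y_j,a_1)-1$ is nilpotent on it. Every $\mathfrak a^iM/\mathfrak a^{i+1}M$ is a quotient of a sum of copies of $M/\mathfrak aM$. So every element of $U$ is unipotent on $u$, and in particular $E(2x,a_1)$ is.

Conjugating by $\Sp(H_1(\Delta))$, we see that $E(2x,b_1)$ and $E(2x,a_1+b_1)$ also lie in $\Gamma(S)$ and are unipotent on $u$. Now apply Lemma \ref{lem:formulas}(2) and Lemma \ref{lem:heis} with $t=t_{2x}=t_x^4$.
\end{proof}

\subsection{Application to all homology classes}

\begin{thm}\label{thm:unip}
Let $S$ be a $G$-surface of genus $g\ge g_k$, and let $x\in H(S)$ be isotropic. Then $t=t_x^4$ lies in $\Gamma(S)$ and is locally unipotent on $H_k(\I(S))$.
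\end{thm}

\begin{proof}
We may assume $x\neq0$. Then $t$ has infinite order, since $\omega((t_x-1)z,z)=\sum_\gamma\omega(\gamma x,z)^2$. We argue by induction on $k$, for all $G$-surfaces at once.

If $g\ge g_0=4+2|G|$, then by Lemma \ref{lem:blocks} there is a block of genus $2$ orthogonal to $x$, and its complement contains a handle. Proposition \ref{prop:local} gives $t\in\Gamma(S)$. This settles the case $k=0$.

Let $k\geq1$ and $r=(k+1)(k+2)$, so that $g_k=2(k+1)(r+|G|)$. Put $R=\Z[t^{\pm1},(t-1)^{-1}]$, and let $\mathcal G(S)\subset\M(S)$ be the preimage of the cyclic group $\langle t\rangle$. For every $G$-surface of genus at least $g_0$ whose homology contains $x$, Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
H_q(\mathcal G(S);R)\cong H_q(\I(S))\otimes_{\Z[t^{\pm1}]}R .
\end{equation}
So we must show that $H_k(\mathcal G(S);R)=0$.

The group $\mathcal G(S)$ fixes $x$, so it acts on $X=X_r(S,x)$. The stabiliser of a simplex $\sigma$ is $\mathcal G(S_\sigma)$. By Proposition \ref{prop:acyclic}, the equivariant homology $H_k^{\mathcal G(S)}(X;R)$ surjects onto $H_k(\mathcal G(S);R)$. It is computed by the spectral sequence
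\[
E^1_{p,q}=\bigoplus_{\sigma}H_q(\mathcal G(S_\sigma);R),
\]
where $\sigma$ runs over representatives of the orbits of $p$-simplices.

Suppose that $p+q=k$ and $p\ge1$. Then $g_k-g_q\ge2pr\ge(p+1)r$, so $S_\sigma$ has genus at least $g_q$. Hence $E^1_{p,q}=0$ by the induction hypothesis. It follows that $H_k(\mathcal G(S);R)$ is generated by the images of the groups $H_k(\mathcal G(S_v);R)$, where $v$ is a vertex. Each $S_v$ has genus at least $g_0$, and so contains a handle. These images are therefore zero by \eqref{eq:shapiro} and Proposition \ref{prop:local}.
\end{proof}

\section{Finite generation}\label{sec:fin}

\textbf{In Sections \ref{ss:arith} and \ref{ss:criterion} we fix a $G$-surface $S$ of genus at least $g_0$, and write $H=H(S)_\Q$ and $\Gamma=\Gamma(S)$.} By Theorem \ref{thm:unip}, $\Gamma$ contains $t_x^4$ for every isotropic $x\in H(S)$. We also fix a block $\Delta$ of genus $3$, with standard curves $a_i,b_i$.

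\subsection{The arithmetic framework}\label{ss:arith}

Let $\bG$ be the centraliser of $G$ in the algebraic group $\Sp(H)$, and let $\bG'$ be the derived subgroup of its identity component. We recall their structure (see \cite{GLLM,Loo}). The group $\bG$ is a product indexed by the simple factors of $\Q[G]$. Over $\mathbb C$, each factor is a product of Galois conjugate symplectic, general linear or orthogonal groups. They act on the multiplicity spaces of the irreducible representations of $G$ in $H$, which have dimension at least $6$ because of $\Delta$. Thus $\bG'$ has one almost $\Q$-simple factor for each simple factor of $\Q[G]$. The connected centre of $\bG$ has compact real points, so $\bG'(\Z)$ has finite index in $\bG(\Z)$.

The diagonal torus of $\Sp(H_1(\Delta;\Q))\subset\bG'$ is split of rank $3$, and maps with finite kernel to every factor. Hence every factor has $\Q$-rank at least $3$. The weights of this torus on $H$ are $0$ and $\pm\varepsilon_i$, with
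\[
H_{\varepsilon_i}=\Q[G]a_i,\qquad H_{-\varepsilon_i}=\Q[G]b_i .
\]
The Lie algebra $\fg$ of $\bG$ is spanned by the $D(v,w)$. Its weight space $\fg_\alpha$ is spanned by the $D(v,w)$ with $v\in H_\mu$, $w\in H_{\mu'}$ and $\mu+\mu'=\alpha$.

For $a\in\{a_i,b_i\}$, put
\[
\fu(a)=\{D(v,a):v\perp a\},\qquad U(a)=\exp\fu(a).
\]
Every $\fg_\alpha$ with $\alpha\ne0$ lies in some $\fu(a)$. The algebra $\fu(a_1)$ is the sum of the weight spaces on which the $\varepsilon_1$-coordinate is positive, and $\fu(b_1)$ is the sum of those on which it is negative. So $U(a_1)$ and $U(b_1)$ are the unipotent radicals of opposite parabolic $\Q$-subgroups, which are proper in every factor of $\bG'$.

We use two classical theorems.

\begin{thm}[Raghunathan, Venkataramana \cite{Rag,Ven94}; see also \cite{Ven14}]\label{thm:RV}
Let $\mathbf H$ be an almost $\Q$-simple group of $\Q$-rank at least $2$, and let $U^\pm$ be the unipotent radicals of two opposite proper parabolic $\Q$-subgroups. Then any finite index subgroups of $U^+(\Z)$ and $U^-(\Z)$ together generate a finite index subgroup of $\mathbf H(\Z)$.
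\end{thm}

\begin{thm}[{superrigidity, \cite[Chapter VIII]{Mar}}]\label{thm:super}
Let $\mathbf H$ be a simply connected semisimple $\Q$-group whose $\Q$-simple factors have $\Q$-rank at least $2$. Every finite-dimensional representation over $\Q$ of an arithmetic subgroup of $\mathbf H$ agrees, on a finite index subgroup, with an algebraic representation of $\mathbf H$ defined over $\Q$. In particular it preserves a lattice.
\end{thm}

Call a basis $X_1,\dots,X_s$ of a Lie algebra \emph{adapted} if the span of $X_i,\dots,X_s$ is an ideal for each $i$.

\begin{lem}\label{lem:basis}
Each $\fu(a)$ has an adapted basis whose exponentials are products of commuting elements $t_x^{\pm4}$, with $x\in H(S)$ isotropic.
\end{lem}

\begin{proof}
Write $S=S_0\natural T$, where $T\subset\Delta$ is the standard handle containing $a$. The orthogonal complement of $a$ is $\Q[G]a\oplus H(S_0)_\Q$, and $H(S_0)$ is generated by simple classes by Lemma \ref{lem:blocks}(3). The span of the $D(\gamma a,a)$ is central in $\fu(a)$ and contains all brackets. So there is an adapted basis consisting of elements $4D(y,a)$, where $y$ is first a simple class of $S_0$ and then of the form $\gamma a$. By \eqref{eq:polar}, $\exp(4D(y,a))=t_{y+a}^4\,t_y^{-4}\,t_a^{-4}$.
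\end{proof}

By Lemma \ref{lem:basis}, $\Gamma\cap U(a)$ has finite index in $U(a)(\Z)$. Applying Theorem \ref{thm:RV} to each factor of $\bG'$ gives the following. For closed surfaces, arithmeticity is a theorem of Looijenga \cite{Loo}, proved from the same criterion under a weaker hypothesis.

\begin{cor}\label{cor:arith}
The group $\Gamma$ has finite index in $\bG(\Z)$. Any finite index subgroups of $\Gamma\cap U(a_1)$ and $\Gamma\cap U(b_1)$ together generate a finite index subgroup of $\Gamma$.
\end{cor}

In particular $\Gamma$ is of type $FP_\infty$ \cite{BS}. It follows that a $\Z[\Gamma]$-module which is finitely generated over $\Z$ is of type $FP_\infty$. For a lattice, tensor it with a resolution of $\Z$. A finite module is a quotient of two lattices, and the general case is an extension of these two.

\subsection{A general finiteness result}\label{ss:criterion}

\begin{lem}\label{lem:nilp}
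Let $\fn\subset\fg$ be a subalgebra consisting of nilpotent endomorphisms, with an adapted basis $X_1,\dots,X_s$. Suppose that each $e_i=\exp X_i$ lies in $\Gamma$ and is locally unipotent on a $\Z[\Gamma]$-module $M$. Put $N=\Gamma\cap\exp\fn$.
\begin{enumerate}
\item For every $z\in M$, the abelian group $\Z[N]z$ is finitely generated.
\item There is a representation $\pi$ of $\fn$ on $M_\Q$ by locally nilpotent operators, such that every element $n$ of the finite index subgroup $\langle e_1,\dots,e_s\rangle\subset N$ acts as $\exp\pi(\log n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N_i$ be the intersection of $\Gamma$ with the exponential of the span of $X_i,\dots,X_s$. Then $N_i$ is a finite union of sets $f\langle e_i\rangle N_{i+1}$, and (1) follows by descending induction on $i$. So $M_\Q$ is a union of finite-dimensional representations of $N$. On each of them $\langle e_1,\dots,e_s\rangle$ acts unipotently, because a nilpotent linear group generated by unipotent elements is unipotent. By Mal'cev's theorem, this action extends uniquely to an algebraic representation of $\exp\fn$. This gives (2).
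\end{proof}

The Lie algebra step of the next proof adapts Steinberg's argument on central extensions \cite{Ste}.

\begin{thm}\label{thm:criterion}
Let $M$ be a finitely generated $\Z[\Gamma]$-module on which $t_x^4$ is locally unipotent for every isotropic $x\in H(S)$. Then $M$ is finitely generated as an abelian group.
\end{thm}

\begin{proof}
\emph{Step 1: logarithms.} By Lemma \ref{lem:basis}, Lemma \ref{lem:nilp} applies to each $\fu(a)$. So for $X\in\fg_\alpha$ with $\alpha\neq0$, and $n$ sufficiently divisible, $\exp(nX)$ lies in $\Gamma$ and is locally unipotent on $M_\Q$. Let $\pi(X)$ be $1/n$ times the logarithm of this operator.

Let $\fn$ be the sum of the $\fg_\alpha$ over the weights in an open half-space. It has an adapted basis of weight vectors, which we may rescale. Lemma \ref{lem:nilp}, applied to $\fn$ and $M_\Q$, shows that $\pi$ is linear on each $\fg_\alpha$. It also shows that
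\begin{equation}\label{eq:bracket}
[\pi(X),\pi(Y)]=\pi([X,Y]),\qquad X\in\fg_\alpha,\ Y\in\fg_\beta,
\end{equation}
whenever the non-zero weights $\alpha$ and $\beta$ are not negative multiples of each other.

\emph{Step 2: a finite-dimensional Lie algebra.} Let $\beta=\mu+\mu'\ne0$, and let $Y=D(v,w)$ with $v\in H_\mu$ and $w\in H_{\mu'}$. Then $v\perp w$. Choose $l\in\{1,2,3\}$ such that $\mu,\mu'\ne\pm\varepsilon_l$. By Lemma \ref{lem:formulas}(1), $Y=[Y',Y'']$, where
\[
Y'=D(v,a_l),\qquad Y''=D(w,b_l).
\]
The weights $\beta',\beta''$ of $Y',Y''$ have $\varepsilon_l$-coordinates $1$ and $-1$, and their sum is non-zero. So $\pi(Y)=[\pi(Y'),\pi(Y'')]$.

Let $\alpha\neq-\beta$ be a negative multiple of $\beta$. None of the pairs
\[
(\alpha,\beta'),\quad(\alpha,\beta''),\quad(\alpha+\beta',\beta''),\quad(\beta',\alpha+\beta'')
\]
consists of negative multiples of each other, as the $\varepsilon_l$-coordinates show. The Jacobi identity therefore gives \eqref{eq:bracket} for $(\alpha,\beta)$. So \eqref{eq:bracket} holds whenever $\alpha+\beta\neq0$.

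Put $\mathfrak l_\alpha=\pi(\fg_\alpha)$ for $\alpha\ne0$, and $\mathfrak l_0=\sum_{\alpha\ne0}[\mathfrak l_\alpha,\mathfrak l_{-\alpha}]$. We claim that $[\mathfrak l_0,\mathfrak l_\beta]\subset\mathfrak l_\beta$ for $\beta\neq0$. Take $h\in[\mathfrak l_\alpha,\mathfrak l_{-\alpha}]$. If $\beta\neq\pm\alpha$, the Jacobi identity and \eqref{eq:bracket} give $[h,\mathfrak l_\beta]\subset\mathfrak l_\beta$. If $\beta=\pm\alpha$, apply this to $\beta'$ and $\beta''$, and use $\pi(Y)=[\pi(Y'),\pi(Y'')]$. This proves the claim, and it follows that $[\mathfrak l_0,\mathfrak l_0]\subset\mathfrak l_0$.

Thus $\mathfrak l=\sum_\alpha\mathfrak l_\alpha$ is a finite-dimensional Lie algebra of operators on $M_\Q$. It is generated by the $\mathfrak l_\alpha$ with $\alpha\ne0$. The elements $\xi$ of these spaces are locally nilpotent on $M_\Q$, and $\operatorname{ad}\xi$ is nilpotent on $\mathfrak l$.

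\emph{Step 3: $M_\Q$ is finite-dimensional.} The span of the locally nilpotent elements of $\mathfrak l$ is stable under each $\exp(\operatorname{ad}\xi)$, which is conjugation by $\exp\xi$. It is therefore stable under each $\operatorname{ad}\xi$, and so equals $\mathfrak l$. Hence $\mathfrak l$ has a basis of locally nilpotent operators. By the Poincar\'e--Birkhoff--Witt theorem, every $z\in M_\Q$ lies in a finite-dimensional $\mathfrak l$-stable subspace $M'$.

By Lemma \ref{lem:nilp}(2), $M'$ is stable under finite index subgroups of $\Gamma\cap U(a_1)$ and $\Gamma\cap U(b_1)$. By Corollary \ref{cor:arith}, it is stable under a finite index subgroup of $\Gamma$. So $\Q[\Gamma]z$ is finite-dimensional. Since $M$ is finitely generated over $\Z[\Gamma]$, the space $M_\Q$ is finite-dimensional.

\emph{Step 4: torsion.} Let $M_{\mathrm{tors}}$ be the torsion subgroup of $M$. Theorem \ref{thm:super}, applied to the simply connected cover of $\bG'$, shows that $\Gamma$ preserves a lattice in $M_\Q$. So $M/M_{\mathrm{tors}}$ is finitely generated over $\Z$. It is then finitely presented over $\Z[\Gamma]$, and hence $M_{\mathrm{tors}}$ is finitely generated over $\Z[\Gamma]$.

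By Lemma \ref{lem:nilp}(1), a torsion element has finite orbits under $\Gamma\cap U(a_1)$ and under $\Gamma\cap U(b_1)$. By Corollary \ref{cor:arith}, its $\Gamma$-orbit is finite. Therefore $M_{\mathrm{tors}}$ is finite.
\end{proof}

\subsection{Applications}

\subsubsection{Torelli groups of covers}

\begin{thm}\label{thm:main}
Let $S$ be a $G$-surface of genus at least $g_k$. Then $H_k(\I(S))$ is a finitely generated abelian group. A finite index subgroup of $\Gamma(S)$ acts on $H_k(\I(S);\Q)$ through an algebraic representation of the simply connected cover of $\bG'$.
\end{thm}

\begin{proof}
We argue by induction on $k$. The sequence $g_k$ is increasing, so we may assume that $H_q(\I(S))$ is finitely generated over $\Z$ for $q<k$. These groups are then of type $FP_\infty$ over $\Z[\Gamma]$, where $\Gamma=\Gamma(S)$.

Take a resolution of $\Z$ by finitely generated free $\Z[\M(S)]$-modules, and form its $\I(S)$-coinvariants. This is a complex $F_*$ of finitely generated free $\Z[\Gamma]$-modules with homology $H_*(\I(S))$. Let $F'_q$ and $F''_q$ be its cycles and boundaries. There are exact sequences
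\[
0\to F''_q\to F'_q\to H_q(\I(S))\to0,\qquad 0\to F'_{q+1}\to F_{q+1}\to F''_q\to0 .
\]
Starting from $F'_0=F_0$, they show that $F'_q$ is of type $FP_\infty$ for $q\le k$. So $H_k(\I(S))$ is finitely generated over $\Z[\Gamma]$. The first statement now follows from Theorems \ref{thm:unip} and \ref{thm:criterion}, and the second from Theorem \ref{thm:super}.
\end{proof}

\begin{cor}\label{cor:partial}
Let $S$ be a $G$-surface of genus at least $g_k$, and let $e$ be a central idempotent of $\Q[G]$. The kernel $\I_e$ of the action of $\M(S)$ on $eH(S)_\Q$ has finitely generated $k$-th homology.
\end{cor}

\begin{proof}
By Corollary \ref{cor:arith}, $\I_e/\I(S)$ is an arithmetic subgroup of the product of the factors of $\bG$ that act on $(1-e)H(S)_\Q$. It is therefore of type $FP_\infty$. By Theorem \ref{thm:main}, the terms $H_p(\I_e/\I(S);H_q(\I(S)))$ of the Lyndon--Hochschild--Serre spectral sequence are finitely generated for $q\le k$.
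\end{proof}

\subsubsection{Centralisers in the Torelli group of a closed surface}

\begin{cor}\label{cor:closed}
Let $G$ act faithfully on a closed connected oriented surface $\Sigma$, preserving the orientation. If $\Sigma/G$ has genus at least $g_k$, then the centraliser of $G$ in the Torelli group of $\Sigma$ has finitely generated $k$-th homology.
\end{cor}

\begin{proof}
The centraliser of $G$ in $\Mod(\Sigma)$ is the group of components of the group of equivariant orientation-preserving diffeomorphisms of $\Sigma$ \cite{BH,MH}, and these components are contractible \cite{EE,ES}. Let $\I'$ be the subgroup of elements that act trivially on $H_1(\Sigma)$ and fix every ramification point. It is normal and of finite index in the group of the statement, so it suffices to show that $H_q(\I')$ is finitely generated for $q\le k$.

Suppose that there are $n$ branch points. Let $S$ be the $G$-surface obtained from $\Sigma/G$ by removing a disc around each of them and one further disc. Let $\Sigma^\circ$ be the complement of the ramification points in $\Sigma$, and let $F$ be the product of $(S^1)^n$ with the unit tangent bundle of $\Sigma^\circ$. A point of $F$ records a tangent ray at one chosen point over each branch point, together with a tangent ray to $\Sigma^\circ$. The action of equivariant diffeomorphisms on $F$ gives a fibration
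\[
F\longrightarrow B\I(S)\longrightarrow B\I' .
\]

The space $F$ is connected and is a torus bundle over $\Sigma^\circ$. The group $\I'$ acts trivially on the homology of the torus, on $H_1(\Sigma)$, and on the classes of the loops around the ramification points. So each $H_j(F)$ has a finite filtration whose quotients are finitely generated trivial $\I'$-modules.

Assume that $H_p(\I')$ is finitely generated for $p<q$, where $q\leq k$. Then the term $E^2_{p,j}$ of the Serre spectral sequence is finitely generated for $p<q$ and all $j$. Hence $E^\infty_{q,0}$ is a subgroup of $E^2_{q,0}=H_q(\I')$ with finitely generated quotient. It is also a quotient of $H_q(\I(S))$, which is finitely generated by Theorem \ref{thm:main}. So $H_q(\I')$ is finitely generated, and the result follows by induction on $q$.
\end{proof}

\end{document}
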